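\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
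\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\LCP}{\operatorname{LCP}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SV}{\mathrm{SV}}

\begin{document}
\title[Koll\'ar valuations and contractibility]{Koll\'ar valuations, normalized volumes and contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the set of Koll\'ar valuations in the dual complex of a klt singularity with a fixed complement is an absolute retract. In particular it is contractible and locally contractible, in every dimension. This set was known to be path connected by a theorem of Liu and Xu, and it need not be locally closed. As a consequence, we determine the homotopy type of the special skeleton of every affine log Calabi--Yau variety: it is that of the simplicial complex formed by the finite sets of regular functions which vanish along a common log canonical place.
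\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Degenerations with klt central fiber are the basic objects of K-stability, both for Fano varieties \cite{LiX14,LXZ22} and for singularities \cite{LiX18,XZ25}. They are encoded by valuations. In this paper we determine the topology of the spaces that these valuations form.

Let $x\in(X,\Delta)$ be a klt singularity. A quasi-monomial valuation centered at $x$ is called a \emph{Koll\'ar valuation} if its graded ring is finitely generated and defines a klt degeneration of $(X,\Delta)$. The divisorial ones are the Koll\'ar components \cite{Xu14}. Each Koll\'ar valuation is a log canonical place of a complement $D$ \cite{XZ25}. It is therefore natural to fix $D$ and to consider the inclusion
\[
\cK\subset\cD ,
\]
where $\cD$ is the space of normalized log canonical places of $(X,\Delta+D)$ centered at $x$, and $\cK$ consists of those which are Koll\'ar valuations.

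The space $\cD$ is an open subset of a compact polyhedron, the dual complex of \cite{dFKX17}. The subset $\cK$ is much harder to describe, since finite generation is a delicate condition. It can have irrational boundary points, and it need not be locally compact (see \cite[section 6]{LXZ22} and Example \ref{e:cubic}). Liu and Xu \cite{LiuX} proved that $\cK$ is path connected. They conjectured that it is locally closed on each simplex of some triangulation, but Liu \cite{Liu26} recently gave a counterexample. So $\cK$ is not a polyhedral set in any naive sense. As far as we know, the problem of finding its homotopy type remained open, even for the fundamental group, and it was not known whether $\cK$ is locally connected.

We settle these questions by proving that
\begin{equation}\label{eq:main}
\cK\ \text{is an absolute retract}
\end{equation}
(Theorem \ref{t:main}). There is no assumption on the dimension, on the singularity or on the complement. More precisely, we obtain the following properties.
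\begin{itemize}
\item[(T1)] The space $\cK$ is contractible. So is the fixed locus in $\cK$ of any finite group of automorphisms of $x\in(X,\Delta)$ which preserves $D$.
\item[(T2)] Given ideals $\fa_1,\dots,\fa_k$ and real numbers $c_1,\dots,c_k\geq 0$, suppose that the inequalities $w(\fa_i)>c_i$ have a common solution in $\cD$. Then their solutions in $\cK$ form a non-empty contractible set. These sets are a basis of the topology of $\cK$.
\item[(T3)] The space $\cK$ is dense in the space $\cM$ of maximal elements of $\cD$, and the inclusion $\cK\subset\cM$ is a homotopy equivalence over every open set.
\end{itemize}

There is a global counterpart. An affine log Calabi--Yau variety $U$ has a \emph{special skeleton} $\cD^{\SV}(U)$, which parametrizes the special degenerations of its log Fano compactifications along log canonical places. Liu \cite{Liu26} proved that it depends only on $U$. It need not be contractible, nor even connected. Let $\mathcal V(U)$ be the simplicial complex whose simplices are the finite sets of non-zero regular functions on $U$ vanishing along a common log canonical place. We show that $\cD^{\SV}(U)$ is an absolute neighborhood retract, and that there is a homotopy equivalence
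\begin{equation}\label{eq:global}
\cD^{\SV}(U)\simeq\mathcal V(U)
\end{equation}
(Theorem \ref{t:global}). Note that neither finite generation nor the singularities of a degeneration appear on the right-hand side.

Let us explain the proof of \eqref{eq:main}. For a suitable positive function $\phi$ on $\cD$, the function $\phi^{\dim X}\vol$ has a unique minimum, and this minimum is a Koll\'ar valuation. This follows from the stable degeneration theorem and the ACC for log canonical thresholds. The idea of moving inside $\cK$ by minimizing the normalized volume for a varying boundary is due to Liu and Xu \cite{LiuX}; it recalls Kerckhoff's lines of minima in Teichm\"uller space \cite{Ker92}. The new step is a continuous construction in the opposite direction. We attach to each $v\in\cK$ an infinite series $\theta_v$ of functions on $\cD$, which depends continuously on $v$ and vanishes only at $v$. Its coefficients can be interpolated freely, and after truncation the minimum falls back into $\cK$. This gives the extension property which defines absolute retracts. That $\theta_v$ has a single zero comes from the maximality of Koll\'ar valuations, a local form of a theorem of Liu \cite{Liu26}.

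Throughout, the complement is fixed. We do not treat the space of all Koll\'ar valuations over $x$ with the weak topology.

The paper is arranged in the following way. Section \ref{s:prel} collects the known results that we use. In section \ref{s:super}, we study the subsets of $\cD$ defined by inequalities as in (T2). In section \ref{s:max}, we prove the maximality of Koll\'ar valuations, and in section \ref{s:min} we minimize the volume on $\cD$. Section \ref{s:main} contains the proof of (T1)--(T3). In section \ref{s:global}, we deduce \eqref{eq:global} and give examples. The facts from general topology are stated in Appendix \ref{a:top}.

\subsection{Conventions}
\begin{itemize}
\item[(1)] The ground field is algebraically closed of characteristic $0$. We use the terminology of \cite{Kol13}.
\item[(2)] In sections \ref{s:prel}--\ref{s:main}, $x$ is a closed point of a normal variety $X$ of dimension $n\geq2$, and $\Delta$ is an effective $\Q$-divisor such that $(X,\Delta)$ is klt. (For $n=1$, all our spaces are points.) We write $(R,\fm)$ for the local ring at $x$, and we shrink $X$ around $x$ without mention.
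\item[(3)] A contractible space is non-empty by definition.
\end{itemize}

\section{Valuations over klt singularities}\label{s:prel}
This section fixes the notation and states the results from the literature on which we rely.

\subsection{Complements and dual complexes}\label{ss:dual}
Let $\Val_{X,x}$ be the set of real valuations of the function field of $X$ centered at $x$. It carries the weakest topology for which all the maps $w\mapsto w(f)$ are continuous. For a non-zero ideal $\fa\subset R$, set $w(\fa):=\min\{w(f)\mid f\in\fa\}$. We write $A_{X,\Delta}$ for the log discrepancy \cite{JM12}, and abbreviate it to $A$. For an $\R$-Cartier divisor $F$, we have $A_{X,\Delta+F}(w)=A(w)-w(F)$.

An \emph{lc place} of an lc pair is a non-trivial valuation with log discrepancy $0$. We will often use the following standard description.
\begin{itemize}
\item[(LC)] On any log resolution, the lc places are exactly the monomial valuations at the generic points of the strata of the union of the divisors with log discrepancy $0$.
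\end{itemize}
In particular the lc places, up to scaling, form a compact polyhedron, and they have only finitely many centers on the resolution.

\begin{definition}
A \emph{complement} of $x\in(X,\Delta)$ is an effective $\Q$-Cartier $\Q$-divisor $D$ such that $(X,\Delta+D)$ is lc and has an lc place centered at $x$. It is \emph{isolated} if all its lc places are centered at $x$. We set
\[
\cD=\cD(D):=\{w\in\Val_{X,x}\mid A(w)=w(D)=1\}.
\]
\end{definition}

The space $\cD$ is metrizable, and it is compact when $D$ is isolated. From now on we fix a complement $D$, and we write $D=\frac1r\dv(h)$ with $h\in\fm$ and $r\in\mathbb Z_{>0}$. Thus $w(h)=r$ for all $w\in\cD$.

\subsection{Koll\'ar valuations}
For $v\in\Val_{X,x}$, let $\gr_vR$ be the graded ring of the filtration by the ideals $\{f\in R\mid v(f)\geq\lambda\}$. Suppose that it is finitely generated and normal, and set $X_v:=\Spec\gr_vR$. A prime divisor $P$ on $X$ specializes to the divisorial part $P_v$ of the subscheme defined by its initial ideal. We extend $P\mapsto P_v$ linearly. Specialization commutes with taking principal divisors:
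\begin{equation}\label{eq:initial}
(\dv f)_v=\dv(\mathrm{in}_vf).
\end{equation}

\begin{definition}[\cite{XZ25,LiuX}]
Let $\Delta'$ be an effective $\R$-divisor with $(X,\Delta')$ klt. A quasi-monomial valuation $v\in\Val_{X,x}$ is a \emph{Koll\'ar valuation of $(X,\Delta')$} if $\gr_vR$ is finitely generated and $(X_v,\Delta'_v)$ is klt. We set
\[
\cK=\cK(D):=\{v\in\cD\mid v\text{ is a Koll\'ar valuation of }(X,\Delta)\}.
\]
\end{definition}

\begin{lemma}\label{l:boundary}
Let $v\in\Val_{X,x}$, and let $\Delta'$ be as above.
\begin{itemize}
\item[(1)] If $v$ is a Koll\'ar valuation of $(X,\Delta'+\sum_ic_i\dv f_i)$, where $c_i\geq0$ and $f_i\in R\setminus\{0\}$, then it is a Koll\'ar valuation of $(X,\Delta')$.
\item[(2)] If $v$ is a Koll\'ar valuation of $(X,\Delta')$ and $f\in R\setminus\{0\}$, then it is a Koll\'ar valuation of $(X,\Delta'+\varepsilon\dv f)$ for all small $\varepsilon>0$.
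\end{itemize}
\end{lemma}
\begin{proof}
The ring $\gr_vR$ does not depend on the boundary. By \eqref{eq:initial}, the two boundaries on $X_v$ differ by an effective $\R$-Cartier divisor. A klt pair stays klt if we remove such a divisor, or if we add a small multiple of it.
\end{proof}

\begin{theorem}[{\cite[Theorem 4.1]{XZ25}}]\label{t:complement}
Let $\Delta'$ be an effective $\Q$-divisor with $(X,\Delta')$ klt. Every Koll\'ar valuation of $(X,\Delta')$ is an lc place of $(X,\Delta'+\Gamma)$ for some complement $\Gamma$ of $x\in(X,\Delta')$.
\end{theorem}

\subsection{Normalized volumes}
The \emph{volume} of $w\in\Val_{X,x}$ is
\[
\vol(w):=\lim_{\lambda\to\infty}\frac{n!}{\lambda^n}\dim R/\{f\mid w(f)\geq\lambda\}.
\]
Following Li \cite{Li18}, the \emph{normalized volume} of a klt pair $(X,\Delta')$ is the function
\[
\hvol_{X,\Delta'}(w):=A_{X,\Delta'}(w)^n\vol(w),
\]
with value $+\infty$ if the log discrepancy is infinite. It is positive \cite{Li18} and invariant under scaling.

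\begin{theorem}[Stable degeneration]\label{t:stable}
Let $\Delta'$ be an effective $\R$-divisor with $(X,\Delta')$ klt. Then $\hvol_{X,\Delta'}$ attains its minimum on $\Val_{X,x}$. The minimizer is unique up to scaling, and it is a Koll\'ar valuation of $(X,\Delta')$.
\end{theorem}

For rational coefficients, this is the combination of \cite{Blu18,LiX18,Xu20,XZ21,XZ25}. For real coefficients, which we do need, see \cite{HLQ23,HLQ24} and \cite{LiuX}.

\begin{proposition}[{\cite[Corollary D]{BFJ14}}]\label{p:cont}
The function $\vol$ is continuous on the space of monomial valuations attached to the divisors lying over $x$ on a log resolution of $\fm$. In particular, if $D$ is isolated, $\vol$ is a continuous positive function on $\cD$.
\end{proposition}

Finally we need the following form of the ACC for log canonical thresholds.

\begin{theorem}[{\cite[Theorem 1.1]{HMX14}}]\label{t:acc}
Fix $n$ and a finite set $I\subset[0,1]$. There is $\varepsilon_0\in(0,1)$ with the following property. Let $(Y,\Sigma)$ be an lc pair of dimension $n$ and $M$ an effective $\Q$-Cartier divisor, where $\Sigma$ and $M$ have coefficients in $I$. If $(Y,\Sigma+(1-\varepsilon_0)M)$ is lc, then $(Y,\Sigma+M)$ is lc.
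\end{theorem}

\section{Superlevel sets and admissible functions}\label{s:super}
In this section, we introduce a class of subsets of $\cD$ and a class of functions on $\cD$. Both are handled by choosing a general element of an ideal.

\subsection{Superlevel sets}
\begin{definition}
An \emph{open superlevel set} is a subset of the form
\[
O=\{w\in\cD\mid w(\fa_i)>c_i\ \text{for}\ i=1,\dots,k\},
\]
where $k\geq0$, the $\fa_i$ are non-zero ideals of $R$ and $c_i\in\R_{\geq0}$.
\end{definition}

These sets include $\cD$ and are stable under finite intersections. The next lemma shows that their closed analogues are again dual complexes.

\begin{lemma}\label{l:cut}
Let $\fa_0=\fm,\fa_1,\dots,\fa_k$ be non-zero ideals of $R$, and $c_0,\dots,c_k\in\Q_{>0}$. Suppose that
\[
Z:=\{w\in\cD\mid w(\fa_i)\geq c_i\ \text{for}\ i=0,\dots,k\}
\]
is non-empty. Then $Z=\cD(D')$ for an isolated complement $D'$ of $x\in(X,\Delta)$.
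\end{lemma}
\begin{proof}
Choose an integer $N\geq2$ such that $N/r$ and all the $N/c_i$ are integers, and set
\[
\fb:=(h^{N/r})+\sum_{i=0}^k\fa_i^{N/c_i}.
\]
Let $w$ be a non-trivial valuation which is non-negative on $R$. Since $(X,\Delta+D)$ is lc,
\begin{equation}\label{eq:cut}
\frac{w(\fb)}N=\min\Bigl\{w(D),\frac{w(\fa_0)}{c_0},\dots,\frac{w(\fa_k)}{c_k}\Bigr\}\leq A(w).
\end{equation}
Equality holds if and only if $w(D)=A(w)$ and $w(\fa_i)\geq c_iA(w)$ for all $i$. In that case $w(\fm)>0$. Hence equality holds if and only if $w$ is a positive multiple of an element of $Z$.

Let $\pi\colon Y\to X$ be a log resolution of $\Delta$ and $\fb$. Write $\fb\cO_Y=\cO_Y(-F)$ and
\[
K_Y+\Sigma=\pi^*(K_X+\Delta)+\tfrac1NF .
\]
By \eqref{eq:cut}, the coefficients of $\Sigma$ are at most $1$, and the lc places of $(Y,\Sigma)$ are the positive multiples of the elements of $Z$. Let $g$ be a general linear combination of generators of $\fb$, and $D':=\frac1N\dv g$. By Bertini's theorem, $\pi^*\dv g=F+H$, where $H$ is reduced, has no component in common with $\Sigma$, and $\Sigma+H$ has simple normal crossing support. The crepant pull-back of $(X,\Delta+D')$ is $(Y,\Sigma+\frac1NH)$. As $1/N<1$, it is lc and has the same lc places as $(Y,\Sigma)$.
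\end{proof}

\subsection{Admissible functions}
\begin{definition}
A function $\phi\colon\cD\to\R$ is \emph{admissible} if it is a finite sum
\[
\phi(w)=c_0-\sum_{i=1}^kc_i\,w(f_i),
\]
with $c_0\in\R$, $c_1,\dots,c_k\in\R_{\geq0}$ and $f_1,\dots,f_k\in R\setminus\{0\}$.
\end{definition}

Admissible functions are continuous. They form a convex cone which contains the constants.

\begin{lemma}\label{l:trunc}
For $f\in R\setminus\{0\}$ and $c\in\Q_{>0}$, the function $w\mapsto\max\{0,1-w(f)/c\}$ is admissible.
\end{lemma}
\begin{proof}
Choose positive integers $k,l$ with $kr=lc$, and let $\fb:=(h^k,f^l)$. For $w\in\cD$ we have $w(\fb)=l\min\{c,w(f)\}$, so the function in question is $1-w(\fb)/(lc)$.

Take a log resolution $Y$ of $\Delta+D$ and $\fb$. By (LC), the elements of $\cD$ have finitely many centers on $Y$. At each of them, $g:=h^k+\lambda f^l$ generates the invertible ideal $\fb\cO_Y$ for all scalars $\lambda$ with at most one exception. So, for a general $\lambda$, we have $w(g)=w(\fb)$ for all $w\in\cD$.
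\end{proof}

\section{Maximality of Koll\'ar valuations}\label{s:max}
For $v,w\in\cD$, write $v\leq w$ if $v(f)\leq w(f)$ for all $f\in R$. This is a partial order. We denote by $\cM=\cM(D)$ the set of maximal elements of $\cD$. The following is the local form of the maximality of special valuations proved in \cite{Liu26}.

\begin{proposition}\label{p:max}
We have $\cK\subset\cM$.
\end{proposition}
\begin{proof}
Let $v\in\cK$ and $w\in\cD$ with $v\leq w$, and let $f\in R\setminus\{0\}$. By Lemma \ref{l:boundary} (2), $v$ is a Koll\'ar valuation of $(X,\Delta+\varepsilon\dv f)$ for some rational $\varepsilon>0$. By Theorem \ref{t:complement}, there is an effective $\Q$-Cartier divisor $\Gamma$ such that $(X,\Delta+\varepsilon\dv f+\Gamma)$ is lc and has $v$ as an lc place. A multiple of $\Gamma$ is the divisor of an element of $R$, so $w(\Gamma)\geq v(\Gamma)$. Therefore
\[
1=A(w)\geq\varepsilon w(f)+w(\Gamma)\geq\varepsilon v(f)+v(\Gamma)=A(v)=1.
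\]
It follows that $w(f)=v(f)$. As $f$ is arbitrary, $w=v$.
\end{proof}

\begin{remark}\label{r:restrict}
In the situation of Lemma \ref{l:cut}, we have
\[
\cK(D')=\cK\cap Z,\qquad\cM(D')=\cM\cap Z .
\]
The first equality holds because being a Koll\'ar valuation depends only on $(X,\Delta)$. The second holds because $v\in Z$ and $v\leq w$ imply $w\in Z$.
\end{remark}

\section{Minimizing the volume on the dual complex}\label{s:min}
In this section, we show that every positive admissible function determines a point of $\cK$. The method is the one of \cite{LiuX}: we apply Theorem \ref{t:stable} to a boundary close to $\Delta+D$. The way we use the ACC is also familiar from \cite{LXZ22}. We give complete arguments in the form that we need.

Let $\varepsilon_0$ be the number given by Theorem \ref{t:acc}, where $I$ consists of $1$ and of the coefficients of $\Delta$ and $D$.

\begin{lemma}\label{l:acc}
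Let $\varepsilon\in(0,\varepsilon_0]$ be rational. Every Koll\'ar valuation of the klt pair $(X,\Delta+(1-\varepsilon)D)$ is an lc place of $(X,\Delta+D)$.
\end{lemma}
\begin{proof}
Set $\Delta':=\Delta+(1-\varepsilon)D$, and let $v$ be a Koll\'ar valuation of $(X,\Delta')$. By Theorem \ref{t:complement}, it is an lc place of $(X,\Delta'+\Gamma)$ for a complement $\Gamma$.

First let $S$ be a divisorial lc place of $(X,\Delta'+\Gamma)$ centered at $x$. For small $\eta>0$, the pair $(X,\Delta'+(1-\eta)\Gamma)$ is klt, and the log discrepancy of $S$ with respect to it is less than $1$. We extract $S$ by \cite[Corollary 1.4.3]{BCHM10} and pass to the ample model of $-S$. This gives a projective birational morphism $\mu\colon Y\to X$ whose only exceptional divisor is $S$, such that $-S$ is $\Q$-Cartier and $\mu$-ample. Every contracted curve lies in $S$, so $\mu^{-1}(x)=S$ as sets.

Denote strict transforms by a subscript $Y$. The divisors $K_Y+S+\Delta_Y$, $D_Y$ and $\Gamma_Y$ are $\Q$-Cartier, since each of them differs from a pull-back by a multiple of $S$. The pair
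\[
(Y,S+\Delta_Y+(1-\varepsilon)D_Y+\Gamma_Y)
\]
is the crepant pull-back of $(X,\Delta'+\Gamma)$, so it is lc. By Theorem \ref{t:acc}, $(Y,S+\Delta_Y+D_Y)$ is lc. Now
\[
K_Y+S+\Delta_Y+D_Y=\mu^*(K_X+\Delta+D)+aS,\qquad a:=A_{X,\Delta+D}(S)\geq0 .
\]
Take any $w\in\cD$. Its center on $Y$ lies in $S$, so $w(S)>0$. Its log discrepancy with respect to $(Y,S+\Delta_Y+D_Y)$ equals $-a\,w(S)$, and it is non-negative. Hence $a=0$.

Next, take a log resolution of $\Delta+D+\Gamma$. By (LC), $v$ is monomial, with positive weights, at the generic point of a stratum. The monomial valuations at this point with positive rational weights are multiples of divisorial lc places of $(X,\Delta'+\Gamma)$ centered at $x$. We have just seen that $A_{X,\Delta+D}$ vanishes on them. Since $A_{X,\Delta+D}$ is linear in the weights, it vanishes at $v$.
\end{proof}

\begin{proposition}\label{p:min}
Suppose that $D$ is isolated. Let $\phi$ be an admissible function which is positive on $\cD$. Then $\phi^n\vol$ has a unique minimizer on $\cD$, and this minimizer belongs to $\cK$.
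\end{proposition}
\begin{proof}
The constant term of $\phi$ is positive, so after scaling we can write $\phi(w)=1-w(F)$, where $F=\sum_ic_i\dv f_i$ and $c_i\geq0$. For a rational number $\varepsilon\in(0,\varepsilon_0]$, set
\[
\Delta_\varepsilon:=\Delta+(1-\varepsilon)D+\varepsilon F .
\]
Then
\begin{equation}\label{eq:Aeps}
A_{X,\Delta_\varepsilon}(w)=(1-\varepsilon)A_{X,\Delta+D}(w)+\varepsilon\bigl(A(w)-w(F)\bigr).
\end{equation}

We claim that $(X,\Delta_\varepsilon)$ is klt near $x$ for small $\varepsilon$. It suffices to check that \eqref{eq:Aeps} is positive for the finitely many exceptional divisors and boundary components $E$ on a log resolution of $\Delta+D+F$. If $A_{X,\Delta+D}(E)>0$, this holds for small $\varepsilon$. Otherwise $w:=\ord_E/A(E)$ belongs to $\cD$, because $D$ is isolated, and $A_{X,\Delta_\varepsilon}(w)=\varepsilon\phi(w)>0$.

Fix such an $\varepsilon$. Let $v$ be the minimizer of $\hvol_{X,\Delta_\varepsilon}$, scaled so that $A(v)=1$. By Theorem \ref{t:stable} and Lemma \ref{l:boundary} (1), $v$ is a Koll\'ar valuation of $(X,\Delta+(1-\varepsilon)D)$ and of $(X,\Delta)$. By Lemma \ref{l:acc} it belongs to $\cD$, hence to $\cK$. Finally, \eqref{eq:Aeps} gives
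\[
\hvol_{X,\Delta_\varepsilon}(w)=\varepsilon^n\phi(w)^n\vol(w)\qquad(w\in\cD).
\]
Distinct elements of $\cD$ are not proportional. So $v$ is the unique minimizer of $\phi^n\vol$ on $\cD$.
\end{proof}

\section{The space $\cK$ is an absolute retract}\label{s:main}
In this section, we prove (T1)--(T3). Let $G$ be a finite group, possibly trivial, of automorphisms of $x\in(X,\Delta)$ which preserves the set $\cD$. Then $G$ preserves $\cK$, $\cM$, the function $\vol$ and the cone of admissible functions. A superscript $G$ denotes the fixed locus.

\subsection{The extension theorem}
\begin{theorem}\label{t:extension}
Suppose that $D$ is isolated. Let $T$ be a metric space and $T_0\subset T$ a closed subset. Every continuous map $\alpha\colon T_0\to\cM^G$ extends to a continuous map $\beta\colon T\to\cM^G$ such that
\[
\beta(T\setminus T_0)\subset\cK^G .
\]
In particular, $\cK^G$ and $\cM^G$ are absolute retracts.
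\end{theorem}
\begin{proof}
\emph{Step 1: a series which detects the order.} For $f\in R\setminus\{0\}$ and $c\in\Q_{>0}$, consider the open set
\[
W_{f,c}:=\{(v,w)\in\cD\times\cD\mid w(f)<c<v(f)\}.
\]
The union of these sets is $\{(v,w)\mid v\not\leq w\}$. Since $\cD\times\cD$ is second countable, there is a sequence $(f_j,c_j)_{j\geq1}$ such that the $W_{f_j,c_j}$ have the same union. Define continuous functions $\psi_j,e_j\colon\cD\to[0,1]$ by
\[
\psi_j(w):=\max\{0,\,1-w(f_j)/c_j\},\qquad
e_j(v):=\min\bigl\{1,\max\{0,\,v(f_j)-c_j\}\bigr\}.
\]
The $\psi_j$ are admissible by Lemma \ref{l:trunc}. Moreover $e_j(v)\psi_j(w)>0$ if and only if $(v,w)\in W_{f_j,c_j}$. Hence the non-negative function
\[
\theta_v:=\sum_{j\geq1}2^{-j}e_j(v)\,\psi_j
\]
satisfies
\begin{equation}\label{eq:theta}
\theta_v(w)=0\iff v\leq w .
\end{equation}

\emph{Step 2: interpolation and truncation.} By Tietze's theorem, each $e_j\circ\alpha$ extends to a continuous function $p_j\colon T\to[0,1]$. Set $s(t):=\min\{1,\operatorname{dist}(t,T_0)\}$, with $s=1$ if $T_0$ is empty. For $t\in T$, define
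\[
\phi'_t:=s(t)+\sum_{j\geq1}2^{-j}\max\{0,\,1-js(t)\}\,p_j(t)\,\psi_j,
\qquad
\phi_t:=\sum_{g\in G}\phi'_t\circ g .
\]
The series converges uniformly on $T\times\cD$. By Proposition \ref{p:cont}, the function
\[
\Phi(t,w):=\phi_t(w)^n\vol(w)
\]
is continuous on $T\times\cD$.

\emph{Step 3: $\Phi(t,\cdot)$ has a unique minimizer $\beta(t)$.} Suppose that $t\notin T_0$. Then $s(t)>0$, and only the indices $j<1/s(t)$ contribute to $\phi'_t$. So $\phi_t$ is admissible and positive. By Proposition \ref{p:min}, the minimizer is unique and lies in $\cK$. It is fixed by $G$, because $\Phi(t,\cdot)$ is $G$-invariant.

Suppose that $t\in T_0$. Then $\phi'_t=\theta_{\alpha(t)}$. Since $\alpha(t)$ is maximal, \eqref{eq:theta} shows that $\phi'_t$ vanishes exactly at $\alpha(t)$. The same holds for $\phi_t$, as $\alpha(t)$ is fixed by $G$. The volume is positive, so the unique minimizer is $\beta(t)=\alpha(t)$.

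\emph{Step 4: continuity.} Let $t_k\to t$ in $T$, and let $w$ be a limit point of $(\beta(t_k))_k$. Passing to the limit in
\[
\Phi(t_k,\beta(t_k))\leq\Phi(t_k,\beta(t)),
\]
we get $\Phi(t,w)\leq\Phi(t,\beta(t))$. So $w=\beta(t)$ by uniqueness. As $\cD$ is compact and metrizable, $\beta(t_k)\to\beta(t)$.

The map $\beta$ takes its values in $\cM^G$ by Proposition \ref{p:max}. The same proposition allows us to apply the construction to any $\alpha$ with values in $\cK^G$, and then $\beta$ has values in $\cK^G$. This gives the last assertion.
\end{proof}

\subsection{The main theorem}
We return to an arbitrary complement $D$. The case $O=\cD$ of the next statement gives \eqref{eq:main} and (T1).

\begin{theorem}\label{t:main}
Let $O\subset\cD$ be a non-empty $G$-stable open superlevel set. Then $\cK^G\cap O$ and $\cM^G\cap O$ are absolute retracts. In particular, they are non-empty and contractible.
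\end{theorem}
\begin{proof}
Let $O$ be defined by the inequalities $w(\fa_i)>c_i$ for $i=1,\dots,k$. We may add all their $G$-translates to the list, as well as the inequality given by $\fa_0=\fm$ and $c_0=0$. This does not change $O$. For each $i$, choose a strictly decreasing sequence of rational numbers $(c_{i,p})_{p\geq1}$ with limit $c_i$, depending only on $c_i$. Set
\[
Z_p:=\{w\in\cD\mid w(\fa_i)\geq c_{i,p}\ \text{for all}\ i\},\qquad
O_p:=\{w\in\cD\mid w(\fa_i)>c_{i,p}\ \text{for all}\ i\}.
\]
These sets are $G$-stable. We have $O_p\subset Z_p\subset O_{p+1}$, and $O=\bigcup_pO_p$. We discard the first terms so that all the $Z_p$ are non-empty.

Let $\mathcal N$ be either $\cK^G$ or $\cM^G$. By Lemma \ref{l:cut}, Remark \ref{r:restrict} and Theorem \ref{t:extension}, each $\mathcal N\cap Z_p$ is an absolute retract. By (R2) in Appendix \ref{a:top}, its open subset $\mathcal N\cap O_p$ is an absolute neighborhood retract, and so is the union $\mathcal N\cap O$. Every compact subset of $\mathcal N\cap O$ lies in one of the contractible subsets $\mathcal N\cap Z_p$. Hence $\mathcal N\cap O$ is non-empty, path connected, and has trivial homotopy groups. By (R3) and (R1), it is an absolute retract.
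\end{proof}

\subsection{Local structure}
The following corollary completes the proof of (T2) and (T3).

\begin{corollary}\label{c:local}
\begin{itemize}
\item[(1)] Every $v\in\cM$ has a basis of neighborhoods in $\cD$ consisting of open superlevel sets.
\item[(2)] The topology of $\cK$ has a basis of contractible open sets, all of whose non-empty finite intersections are contractible.
\item[(3)] The set $\cK$ is dense in $\cM$. For every open subset $V\subset\cD$, the inclusion $\cK\cap V\subset\cM\cap V$ is a homotopy equivalence.
\end{itemize}
\end{corollary}
\begin{proof}
(1) Let $V$ be an open neighborhood of $v$. Choose a rational number $c_0$ with $0<c_0<v(\fm)$. The set $Z:=\{w\in\cD\mid w(\fm)\geq c_0\}$ is compact by Lemma \ref{l:cut}. For each $w\in Z\setminus V$, we have $v\not\leq w$, so there are $f$ and $c$ with $w(f)<c<v(f)$. By compactness, there are finitely many pairs $(f_i,c_i)$ with $c_i<v(f_i)$ such that the open sets $\{w\mid w(f_i)<c_i\}$ cover $Z\setminus V$. The inequalities $w(\fm)>c_0$ and $w(f_i)>c_i$ then define a neighborhood of $v$ contained in $V$.

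(2) This follows from (1), Proposition \ref{p:max} and Theorem \ref{t:main}.

(3) By (1), the non-empty open superlevel sets $O\subset V$ cover $\cM\cap V$. For each of them, $\cK\cap O$ and $\cM\cap O$ are non-empty and contractible. This proves the density. It also shows, by (R4), that the inclusion is a weak homotopy equivalence. Both spaces are absolute neighborhood retracts by (R2), and we conclude by (R3).
\end{proof}

\section{Special skeleta of log Calabi--Yau varieties}\label{s:global}
In this section, we apply Theorem \ref{t:main} to affine cones. The notation $X$, $\Delta$, $D$ now refers to a projective situation, as in \cite{Liu26}.

\subsection{The cone construction}
Let $(X,D)$ be a projective lc pair of positive dimension with $K_X+D\sim_\Q0$. Let $0\leq\Delta\leq D$ be a $\Q$-divisor such that $(X,\Delta)$ is a klt log Fano pair. Then $B:=D-\Delta$ is ample, so
\[
U:=X\setminus\operatorname{Supp}B
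\]
is affine. When $D$ is reduced, $U=X\setminus D$ is an \emph{affine log Calabi--Yau variety} in the sense of \cite{Liu26}, and every such variety arises in this way.

Let $\LCP(X,D)$ be the cone of lc places, to which we add the trivial valuation. For a sufficiently divisible $l$, let $L:=lB$, which is very ample, and let $s_0$ be its canonical section. Set $R:=\bigoplus_{m\geq0}H^0(X,mL)$. A valuation $v\in\LCP(X,D)$ is \emph{special} if $\gr_vR$ is finitely generated and the resulting log Fano degeneration of $(X,\Delta)$ is klt. It is \emph{maximal} if no other $w\in\LCP(X,D)$ satisfies $w\geq v$ on $\cO(U)$. We set
\[
\cD^{\SV}:=\{v\ \text{special}\mid v(B)=1\},\qquad
\cD^{\max}:=\{v\ \text{maximal}\mid v(B)=1\}.
\]
For reduced $D$, the first space is the special skeleton $\cD^{\SV}(U)$.

We recall the cone construction used in \cite{LiuX,Liu26}. Let $C:=\Spec R$, with vertex $o$, and let $\Delta_C$ be the cone over $\Delta$. Then $o\in(C,\Delta_C)$ is klt, and $B_C:=\frac1l\dv s_0$ is a complement \cite[Lemma 3.1]{Kol13}. The crepant pull-back of $(C,\Delta_C+B_C)$ to the total space of $L^{-1}$ is locally the product of $(X,D)$ and $(\mathbb A^1,0)$. So its lc places centered at $o$ are the valuations
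\[
\sum_ms_m\longmapsto\min_m\{v(s_m)+cm\},\qquad v\in\LCP(X,D),\ c>0 .
\]
The normalization of subsection \ref{ss:dual} reads $v(B)+c/l=1$. We obtain a homeomorphism
\begin{equation}\label{eq:cone}
\{v\in\LCP(X,D)\mid v(B)<1\}\xrightarrow{\ \sim\ }\cD(B_C),\qquad v\mapsto\tilde v .
\end{equation}
The homogeneous elements of $R$ have the form $fs_0^m$ with $f\in\cO(U)$, every $f$ occurs for large $m$, and
\begin{equation}\label{eq:tilde}
\tilde v(fs_0^m)=v(f)+lm .
\end{equation}

The rings $\gr_{\tilde v}R$ and $\gr_vR$ coincide, and the degeneration of $C$ is the cone over the degeneration of $X$. Thus $\tilde v$ is a Koll\'ar valuation if and only if $v$ is special.

Maximality is preserved as well. By \eqref{eq:tilde}, we have $\tilde v\leq\tilde w$ if and only if $v\leq w$ on $\cO(U)$. Since $L$ is globally generated,
\[
l\,v(B)=-\min\{v(s/s_0)\mid s\in H^0(X,L)\}.
\]
So $v\leq w$ on $\cO(U)$ implies $w(B)\leq v(B)$, and $w$ stays in the source of \eqref{eq:cone}. Hence $\tilde v$ is maximal if and only if $v$ is maximal.

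\subsection{The homotopy type}
\begin{definition}
The \emph{vanishing complex} $\mathcal V$ is the simplicial complex whose simplices are the non-empty finite subsets $\{f_1,\dots,f_k\}\subset\cO(U)\setminus\{0\}$ for which there is $v\in\LCP(X,D)$ with $v(f_i)>0$ for all $i$. For reduced $D$, we write $\mathcal V(U)$.
\end{definition}

\begin{theorem}\label{t:global}
\begin{itemize}
\item[(1)] The space $\cD^{\SV}$ is an absolute neighborhood retract.
\item[(2)] For every simplex $\{f_1,\dots,f_k\}$ of $\mathcal V$, the set
\[
\{v\in\cD^{\SV}\mid v(f_i)>0\ \text{for all}\ i\}
\]
is non-empty and contractible.
\item[(3)] The space $\cD^{\SV}$ is homotopy equivalent to $\mathcal V$.
\item[(4)] The inclusion $\cD^{\SV}\subset\cD^{\max}$ has dense image and is a homotopy equivalence.
\end{itemize}
\end{theorem}
\begin{proof}
Let $v_0$ be the image of the trivial valuation under \eqref{eq:cone}. Being special and being maximal are invariant under scaling. Therefore $(v,\tau)\mapsto\widetilde{\tau v}$ gives compatible homeomorphisms
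\begin{equation}\label{eq:product}
\cD^{\SV}\times(0,1)\cong\cK(B_C)\setminus\{v_0\},\qquad
\cD^{\max}\times(0,1)\cong\cM(B_C)\setminus\{v_0\}.
\end{equation}
Thus $\cD^{\SV}$ is a retract of an open subset of an absolute retract, and (1) follows from (R2). Assertion (4) follows from Corollary \ref{c:local} (3).

For (2), choose $m$ such that all the $f_is_0^m$ belong to $R$. By \eqref{eq:tilde}, the conditions $v(f_i)>0$ are equivalent to $\tilde v(f_is_0^m)>lm$. They define an open superlevel set $O$ which does not contain $v_0$. It is non-empty, since we can scale the valuation in the definition of $\mathcal V$ so that $v(B)<1$. Under \eqref{eq:product}, $\cK(B_C)\cap O$ is the product of $(0,1)$ with the set in (2). It remains to apply Theorem \ref{t:main}.

For (3), let $v\in\cD^{\SV}$. It is maximal by Proposition \ref{p:max}, so it is not bounded above on $\cO(U)$ by the trivial valuation. This means that $v(f)>0$ for some non-zero $f\in\cO(U)$. Hence the open sets $\{v\in\cD^{\SV}\mid v(f)>0\}$ cover $\cD^{\SV}$. By (2), the nerve of this cover is $\mathcal V$, and its non-empty finite intersections are contractible. We conclude by (R5).
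\end{proof}

\begin{corollary}\label{c:unit}
Let $U$ be an affine log Calabi--Yau variety.
\begin{itemize}
\item[(1)] The special skeleton $\cD^{\SV}(U)$ is non-empty if and only if some non-zero regular function on $U$ vanishes along an lc place.
\item[(2)] If $u\in\cO(U)$ is a non-constant unit, then $\{v\in\cD^{\SV}(U)\mid v(u)>0\}$ is contractible.
\end{itemize}
\end{corollary}
\begin{proof}
The first assertion follows from Theorem \ref{t:global} (3). For the second, since $X$ is normal and projective, $u$ vanishes along some prime divisor. This divisor is a component of $D$, hence an lc place. So $u$ is a vertex of $\mathcal V(U)$, and Theorem \ref{t:global} (2) applies.
\end{proof}

\subsection{Examples}
\begin{example}\label{e:cubic}
Let $X=\mathbb P^2$, $\Delta=0$, and let $D$ be an irreducible nodal cubic. The dual complex is a circle. By \cite[section 6]{LXZ22}, the monomial valuation with weights $(1,t)$ on the two branches of the node is special exactly when
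\[
\frac{7-3\sqrt5}2<t<\frac{7+3\sqrt5}2 .
\]
For the cone, these valuations form an open sector in $\cK$. Its apex $v_0$ belongs to $\cK$, while its two sides do not. So $\cK$ is not locally compact at $v_0$. In particular, \eqref{eq:main} cannot be improved to say that $\cK$ is a polyhedron, or a retract of $\cD$.
\end{example}

\begin{example}\label{e:markov}
Let $u=xyz+x^2+y^2+z^2$, $S=\{u=0\}\subset\mathbb A^3$ and $U=\mathbb A^3\setminus S$. Liu \cite{Liu26} shows that $\cD^{\SV}(U)$ has two connected components, one of which is the point $\ord_S$. He also shows that, for any finite triangulation of the dual complex, $\cD^{\SV}(U)$ fails to be locally closed on some simplex. By Theorem \ref{t:global} (1), it is nevertheless locally contractible at every point. By Corollary \ref{c:unit} (2), its parts $\{v(u)>0\}$ and $\{v(u)<0\}$ are contractible. The first one is therefore the point $\ord_S$.
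\end{example}

\appendix
\section{Absolute retracts}\label{a:top}
A metrizable space $Y$ is an \emph{absolute retract} if, for every metric space $T$ and every closed subset $T_0\subset T$, each continuous map $T_0\to Y$ extends continuously to $T$. It is an \emph{absolute neighborhood retract} (ANR) if each such map extends to a neighborhood of $T_0$. We use the following classical facts. See \cite{Hu65} for (R1) and (R2), \cite{Hu65,Mil59} for (R3), \cite[Theorem 6]{McC66} for (R4) and \cite[Corollary 4G.3]{Hat02} for (R5).

\begin{itemize}
\item[(R1)] A space is an absolute retract if and only if it is a contractible ANR.
\item[(R2)] Open subsets and retracts of an ANR are ANRs. A metrizable space covered by open ANRs is an ANR.
\item[(R3)] An ANR is locally contractible and has the homotopy type of a CW complex. Hence a weak homotopy equivalence between ANRs is a homotopy equivalence.
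\item[(R4)] Let $p\colon Y'\to Y$ be continuous, and let $\mathcal U$ be an open cover of $Y$ which is stable under non-empty finite intersections. If $p^{-1}(V)\to V$ is a weak homotopy equivalence for all $V\in\mathcal U$, then so is $p$.
\item[(R5)] If all the non-empty finite intersections of an open cover of a paracompact space are contractible, then the space is homotopy equivalent to the nerve of the cover.
\end{itemize}

\end{document}
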